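\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newcommand{\grp}[1]{{\mathbf{#1}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bs}{\backslash}
\newcommand{\iii}{\mathrm{i}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\hhh}{\mathfrak{h}}
\newcommand{\zzz}{\mathfrak{z}}
\newcommand{\PE}{\mathfrak{P}}
\newcommand{\IE}{\mathfrak{IE}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\Nul}{\mathcal{N}}
\newcommand{\Mul}{\mathcal{M}}
\newcommand{\Sec}{\mathcal{E}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\WW}{\widetilde W}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Int}{\operatorname{Int}}
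\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\dist}{\operatorname{-dist}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sprod}[2]{\left\langle#1,#2\right\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[On the distinguished spectrum of a reductive pair]{On the distinguished spectrum of a reductive group with respect to a reductive subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
Lapid and Offen attached to a reductive group $G$ over a number field and a reductive subgroup $H$ the $H$-distinguished automorphic spectrum, and asked whether it has a Langlands decomposition. We prove that it does for every pair $(G,H)$. More precisely, an Eisenstein series in general position, induced from an arbitrary automorphic form, is distinguished if and only if the inducing form is distinguished by the inner periods attached to the $H$-orbits on the flag variety. For a symmetric pair the only Levi subgroups that contribute are those whose split center, modulo that of $G$, is inverted by a conjugate of the involution.
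\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a connected reductive group over a number field $F$ with adele ring $\A$, and let $H$ be a reductive $F$-subgroup. Write $[G]=A_GG(F)\bs G(\A)$ and let $[H]_G$ be the image of $H(\A)$ in $[G]$. The period
\[
\Per(f)=\int_{[H]_G}f(h)\ dh
\]
converges when $f$ is rapidly decreasing. It may diverge on Eisenstein series, and even on square-integrable automorphic forms. Lapid and Offen \cite{LO} got around this by duality. Let $\Nul$ be the space of pseudo Eisenstein series all of whose translates have period zero. The $H$-distinguished spectrum $L^2_{H\dist}([G])$ is the orthogonal complement of $\Nul$ in $L^2([G])$. In the same spirit we call any automorphic form $H$-distinguished if it is orthogonal to $\Nul$.

Lapid and Offen determined this spectrum for $(\GL_{2n},\Sp_n)$, using Yamana's computation of symplectic periods \cite{Ya}. They bounded it from both sides for $(\Sp_{2n},\Sp_n\times\Sp_n)$. They asked whether in general it is built from discrete distinguished spectra of Levi subgroups, as $L^2([G])$ is built from discrete spectra. They formulated a conjecture only for the second pair \cite[Conjecture 8.5]{LO}, and left both inclusions open.

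In this paper we answer the question for every pair $(G,H)$. The subgroup need not be symmetric, spherical or connected. Let $Q=L\ltimes U$ be a parabolic subgroup. Each double coset $H(F)\gamma Q(F)$ gives an \emph{inner period} on $L$, by integration over $Q\cap\gamma^{-1}H\gamma$ (see \S\ref{sec: cosets}). For $\lambda\in\iii(\aaa_L^G)^*$ let $\DD_Q(\lambda)$ be the part of $L^2_{\disc}([L])$ whose twist by $\lambda$ is distinguished, in the same dual sense, by the collection of inner periods. Our main result (Theorem \ref{thm: L2}) is
\begin{equation}\label{eq: main}
L^2_{H\dist}([G])=\bigoplus_{[L]}\IE_L\bigl(\{\psi:\psi(\lambda)\in\Ind\DD_Q(\lambda)\text{ for almost all }\lambda\}\bigr).
\end{equation}
Here $[L]$ ranges over the associate classes of Levi subgroups and $\IE_L$ is Langlands's integral of Eisenstein series. We deduce \eqref{eq: main} from a global counterpart of the geometric lemma, valid for arbitrary automorphic forms on $L$ (Theorem \ref{thm: GL}). It says that outside countably many hyperplanes, an Eisenstein series is $H$-distinguished exactly when its inducing form is distinguished by the inner periods.

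For a symmetric pair the answer is simpler (Theorem \ref{thm: sym}). A Levi subgroup contributes only if a rational conjugate of the involution preserves it and acts as $-1$ on $\aaa_L^G$. The space $\DD_Q(\lambda)$ is then almost everywhere the discrete distinguished spectrum of $L$ with respect to the resulting symmetric subgroups. The conjecture of Lapid and Offen is a special case. As another example, the distinguished spectrum of $\GL_n$ over a quadratic extension, with respect to the quasi-split unitary group, is the entire contribution of the Galois invariant cuspidal data (Corollary \ref{cor: unitary}). For an arbitrary pair, if some rational point of $G/Q$ has trivial stabilizer in $H$, then every cuspidal datum of $L$ contributes in full (Corollary \ref{cor: free}).

The inclusion $\subseteq$ in \eqref{eq: main} comes from unfolding. The substance is in the opposite inclusion, which rules out cancellation among the double cosets. There are usually infinitely many of them, the discrete spectrum may have multiplicities, and the inner periods may diverge on the forms in question. We therefore compute no period of an Eisenstein series. Instead we show that if $f\in\Nul$, then the constant term of $f$ along the \emph{opposite} parabolic subgroup, modified by a suitable multiplier, has vanishing inner periods. The main estimate (Proposition \ref{prop: decay}) is that one differential operator on $L$, independent of the level, makes the constant terms of all theta series of $H\bs G$ decay in a half-space. This allows an adelic version of Langlands's lemma on the asymptotics of matrix coefficients \cite[Lemma 3.12]{La}. The outcome is a global analogue of Casselman's pairing between Jacquet modules.

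Regularized periods of Eisenstein series were studied for Galois pairs in \cite{JLR,LR} and for general reductive subgroups by Zydor \cite{Zy}. The subdivision into cones in \S\ref{sec: decay} follows \cite{Zy} (see also \cite{Sa}). The use of entire multipliers with prescribed zeros is borrowed from \cite{BLZZ}, and here it depends on a theorem of M\"uller \cite{Mu}. Wang and Xin \cite{WX} obtained an upper bound for the distinguished spectrum of a quasi-split unitary group with respect to a symplectic group. Boisseau \cite{Bo} gave the spectral expansion of the Rankin--Selberg period. For symmetric spaces, Chaudouard and Chen \cite{CC} study the distinction of induced representations in general position and prove vanishing results for regularized periods. Their work is close in spirit to Lemma \ref{lem: nonopen}. The shape of Theorem \ref{thm: sym} recalls the local decomposition according to boundary degenerations in \cite{SV}.

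Two limitations should be stated. First, \eqref{eq: main} reduces the distinguished spectrum to discrete spectra but does not determine the latter, although Corollary \ref{cor: residues} supplies residual constituents. Second, the pseudo Eisenstein series of \cite[\S6.2]{LO} come from sections holomorphic in a tube of unspecified large radius. We take the radius to be infinite throughout, and we do not study the dependence on the class of test functions.

The paper is arranged as follows. After the preliminaries (\S\ref{sec: notation}) we define the inner periods (\S\ref{sec: cosets}) and prove the main estimate (\S\ref{sec: decay}). We pass to the opposite parabolic subgroup in \S\ref{sec: opposite} and prove the main results in \S\ref{sec: main}. Symmetric pairs are treated in \S\ref{sec: sym}.

\section{Notation and preliminaries}\label{sec: notation}
\subsection{General notation}
From now on algebraic groups are in boldface and their groups of rational points are in ordinary type. Restriction of scalars changes none of our objects, so we take $F=\Q$ until \S\ref{sec: examples}.

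Fix a maximal split torus $\grp T$, a minimal parabolic subgroup $\grp P_0=\grp M_0\ltimes\grp U_0$ containing it, and a maximal compact subgroup $K=\prod K_v$ in good position. Let $W$ be the relative Weyl group. Parabolic subgroups $\grp P=\grp M\ltimes\grp U_P$ are defined over $F$, with $\grp M\supseteq\grp T$. The symbols $A_M$, $\aaa_M$, $\aaa_M^G$, $\rho_P$ and $\delta_P$ are as in \cite{MW}. We let $H_P$ take values in $\aaa_M^G$ and put $\psi_\lambda=e^{\sprod\lambda{H_P(\cdot)}}\psi$. Right translation is denoted by $R$.

For a subgroup $\grp S$ let $[S]_G=(A_G\cap\grp S(\A))S\bs\grp S(\A)$, with the measure coming from a left Haar measure. Let $\YY_P=A_G\grp U_P(\A)M\bs\grp G(\A)$. A function $\phi$ on $\YY_P$ gives functions
\[
\phi^k(m)=\delta_P(m)^{-\frac12}\phi(mk),\qquad k\in K,
\]
on $[M]_G$. We write $(\cdot,\cdot)$ for the \emph{bilinear} integration pairing on $[M]_G$, and put $(\phi,\psi)=\int_K(\phi^k,\psi^k)\,dk$ on $\YY_P$. For a space $\mathcal V$ of functions on $[M]_G$, let $\Ind_P\mathcal V$ be the space of $K$-finite $\phi$ with $\phi^k\in\mathcal V$ for all $k$. The constant term $f\mapsto f_P$ is adjoint to
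\[
\Eis\phi(g)=\sum_{\gamma\in P\bs G}\phi(\gamma g).
\]

Let $\norm g\ge1$ be the height of $\Ad(g)$ and let $\norm g_P=\inf_{x\in\grp U_P(\A)M}\norm{xg}$. Moderate growth and rapid decay on $\YY_P$ refer to $\norm\cdot_P$. We use four standard estimates (see \cite[I.2]{MW} and \cite[\S2.2]{LO}). For every $N'$ there is $N$ such that
\begin{equation}\label{eq: Eisbound}
\sum_{\gamma\in P\bs G}\norm{\gamma g}_P^{-N}\ll\norm g_G^{-N'}.
\end{equation}
There is $c>0$ such that for $u\in\grp U_0(\A)$, dominant $Z\in\aaa_0^G$ and $y$ in a compact set,
\begin{equation}\label{eq: Siegel}
\norm{ue^Zy}_G\gg e^{c\norm Z}.
\end{equation}
If $P$ is standard and $\omega\in(\aaa_M^G)^*$ is dominant, then
\begin{equation}\label{eq: height}
\sprod\omega{H_P(xg)}\le C(1+\log\norm g),\qquad x\in G\grp U_0(\A),\ g\in\grp G(\A).
\end{equation}
Finally, there is $N_0$ such that for $h\in C_c^\infty(\grp G(\A))$ and any function $\phi$ on $\YY_P$,
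\begin{equation}\label{eq: conv}
\abs{R(h)\phi(g)}\ll_h\norm g_P^{N_0}\int_{g\cdot\operatorname{supp}h}\abs\phi,
\end{equation}
where the integral is taken in $\YY_P$.

\subsection{Pseudo Eisenstein series and multipliers}
Let $\Sec_P$ be the space of entire functions $\varphi$ on $(\aaa_M^G)^*_\C$, rapidly decreasing in vertical strips, with values in a finite-dimensional space of $K$-finite cusp forms on $\YY_P$ which transform by $\delta_P^{1/2}$ under $A_M$. For $\grp Q=\grp L\ltimes\grp U\supseteq\grp P$ put
\[
\theta^Q_\varphi(g)=\sum_{\gamma\in P\bs Q}\int_{\Re\lambda=\lambda_0}\varphi(\lambda)_\lambda(\gamma g)\ d\lambda.
\]
This does not depend on $\lambda_0$, and it is rapidly decreasing on $\YY_Q$ with all its derivatives. We write $\theta_\varphi=\theta^G_\varphi=\Eis\theta_\varphi^Q$. Let $\PE_Q$ be the span of the $\theta^Q_\varphi$ for all $P\subseteq Q$, and let $\PE=\PE_G$. Define $\PE([L]_G)$ and $\PE([L])$ in the same way on the group $L$. Then $\PE_Q=\Ind_Q\PE([L]_G)$.

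Let $\hhh\supseteq\aaa_0$ be the real span of the cocharacters of a maximal torus of $\grp M_0$ over $\C$. Let $\WW^L$ be the absolute Weyl group of $L$. Fix a $\WW^G$-invariant inner product on $\hhh$ which is the Killing form on the semisimple part. We identify the center $\zzz_L$ of the enveloping algebra of $L$ with the $\WW^L$-invariant polynomials on $\hhh_\C^*$. It acts on functions on $\YY_Q$ by $(z\phi)^k=z(\phi^k)$. This action commutes with $R$, and it is compatible with constant terms and the inclusions $\zzz_L\subseteq\zzz_M$.

Let $\Mul_L\supseteq\zzz_L$ be the algebra of $\WW^L$-invariant entire functions on $\hhh^*_\C$ of polynomial growth in vertical strips. Suppose $M\subseteq L$ and the values of $\varphi\in\Sec_P$ have infinitesimal character $\chi$, which is orthogonal to $\aaa_M$. For $\beta\in\Mul_L$ put $(\beta\varphi)(\lambda)=\beta(\chi+\lambda)\varphi(\lambda)$, and extend this linearly to $\Sec_P$.

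Let $\psi$ be an automorphic form on $\YY_Q$ with generalized infinitesimal character $\xi$ under $\zzz_L$. By unfolding and Mellin inversion, $(\theta^Q_\varphi,\psi)$ depends only on derivatives of $\varphi$ of bounded order at the points where $\chi+\lambda\in-\WW^L\xi$. In this pairing $\beta$ can therefore be replaced by a polynomial. Automorphic forms separate the elements of $\PE_Q$, so $\beta\theta_\varphi^Q=\theta^Q_{\beta\varphi}$ defines an action of $\Mul_L$ on $\PE_Q$, and
\begin{equation}\label{eq: jet}
(\beta\phi,\psi)=(\phi,\psi)\quad\text{if $\beta-1$ vanishes to sufficiently high order at $-\xi$.}
\end{equation}
We abbreviate this condition to ``$\beta\equiv1$ at $-\xi$''. If $\beta(-\xi)\ne0$ then some polynomial $\beta'$ in $\beta$ satisfies $\beta'\beta\equiv1$ at $-\xi$. The same discussion applies to $\PE([L]_G)$. Note that left translation by an element of $A_L$ is given by an exponential function in $\Mul_L$.

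\begin{lemma}\label{lem: stable}
Let $\mathcal V$ be a right invariant space of continuous functions of moderate growth on $[L]_G$. Then its annihilator in $\PE([L]_G)$ is stable under $\Mul_L$.
\end{lemma}

\begin{proof}
Let $f$ be in the annihilator. Suppose first that $\beta$ is the Fourier--Laplace transform of a function in $C_c^\infty(\hhh)$. By Arthur's multiplier theorem \cite[Theorem III.4.2]{A2}, for every $h\in C_c^\infty(\grp L(\A))$ which is bi-finite under $K\cap\grp L(\A)$ there is another such function $h_\beta$ with $R(h)\beta f=R(h_\beta)f$. This lies in the annihilator. Letting $R(h)\beta f$ tend to $\beta f$, we get the assertion for $\beta$.

Any $\beta\in\Mul_L$ is a locally uniform limit of such transforms, with uniform polynomial bounds in each vertical strip: multiply by a Gaussian and then cut off the inverse transform. The lemma follows by continuity.
\end{proof}

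\subsection{The setup}\label{sec: setup}
Fix a reductive subgroup $\grp H$. The period $\Per$ converges on functions of sufficiently fast polynomial decay \cite[Proposition 1]{AGR}. Put
\[
\Nul=\{f\in\PE:\Per(R(g)f)=0\text{ for all }g\in\grp G(\A)\}.
\]
This space is stable under complex conjugation, so its orthogonal complement is the same for the bilinear and the hermitian pairing.

Fix a proper parabolic subgroup $\grp Q=\grp L\ltimes\grp U$, with opposite $\bar{\grp Q}=\grp L\ltimes\bar{\grp U}$. Fix $\omega$ in the open positive chamber of $(\aaa_L^G)^*$ and let $\omega^\vee\in\aaa_L^G$ be dual to it. The stabilizer of $\omega^\vee$ in $\WW^G$ is $\WW^L$.

\begin{definition}
A multiplier $\beta\in\Mul_L$ is \emph{transverse} if it is a finite product of functions $\xi\mapsto b(\sprod\xi Z)$, where $b\not\equiv0$ is entire and $Z\in\hhh$ satisfies $\sprod\omega Z\ne0$.
\end{definition}

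The zero set of a transverse multiplier is a countable union of hyperplanes, none of them parallel to $\omega$. The notion is the same for $(Q,\omega)$ and $(\bar Q,-\omega)$. Each transverse multiplier constructed below, for either pair, depends only on $H$ and on finitely many $K$-types and infinitesimal characters of cusp forms. They therefore all lie in one countable, multiplicatively closed set $\BB$ of transverse multipliers.

For $P,P'$ with the same Levi part let $M_{P'|P}(\lambda)$ be the global intertwining operator. Put $(M_{P'|P}\varphi)(\lambda)=M_{P'|P}(\lambda)\varphi(\lambda)$. This commutes with multipliers.

\begin{lemma}\label{lem: poles}
Let $P,P'$ have Levi part $M\subseteq L$, with $P\cap L=P'\cap L$, and let $\varphi\in\Sec_P$. There is $\beta\in\BB$ such that $\varphi'=M_{P'|P}(\beta\varphi)$ lies in $\Sec_{P'}$. Moreover $\theta_{\beta'\varphi'}=\theta_{\beta'\beta\varphi}$ for all $\beta'\in\Mul_L$.
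\end{lemma}

\begin{proof}
On the values of $\varphi$, the operator $M_{P'|P}(\lambda)$ is a product of operators $M_\alpha(\sprod\lambda{\alpha^\vee})$ between finite-dimensional spaces \cite[IV.4.1]{MW}. Here $\alpha$ ranges over the reduced roots separating $P$ from $P'$. These are not roots of $L$, so $\sprod\omega{\alpha^\vee}\ne0$.

By \cite{Mu}, the matrix coefficients of $M_\alpha$ are meromorphic functions of finite order. Choose an entire $b_0\not\equiv0$ of finite order such that $b_0M_\alpha$ is entire of finite order. For large $j$, both $b_\alpha(s)=b_0(s)\exp(s^{4j+2})$ and $b_\alpha M_\alpha$ are bounded in vertical strips. Take
\[
\beta(\xi)=\prod_\alpha\prod_{w\in\WW^L}b_\alpha(\sprod\xi{w\alpha^\vee}).
\]

The constant term formula, the adjunction formula and the functional equations \cite[II.1.7, II.1.8, IV.1.10]{MW} show that $\theta_{\beta'\varphi'}$ and $\theta_{\beta'\beta\varphi}$ have the same pairing with every cuspidal Eisenstein series. Their difference is then orthogonal to $\PE$, so it is zero.
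\end{proof}

\section{Double cosets}\label{sec: cosets}
Let $\mathbb X=A_G\grp H(\A)\bs\grp G(\A)$. For $\Phi\in C_c^\infty(\mathbb X)$ define the theta series
\[
\Theta_\Phi(g)=\sum_{\gamma\in H\bs G}\Phi(\gamma g).
\]
If $\Phi$ is the push-forward of $h\in C_c^\infty(\grp G(\A))$ then
\begin{equation}\label{eq: theta}
(f,\Theta_\Phi)=\Per(R(h)f).
\end{equation}
By \eqref{eq: conv}, $\Theta_\Phi$ has uniform moderate growth, with an exponent independent of $\Phi$. The space $\Nul$ is the annihilator of the theta series, so it is stable under $\Mul_G$.

For $\gamma\in G$ let $\grp Q_\gamma=\grp Q\cap\gamma^{-1}\grp H\gamma$. Write $\gamma'\sim\gamma$ if $\gamma'q_{\gamma'}\in\grp H(\A)\gamma$ for some $q_{\gamma'}\in\grp Q(\A)$. Conjugation by $q_{\gamma'}$ then identifies $\grp Q_\gamma(\A)$ with $\grp Q_{\gamma'}(\A)$, and we use it to match left Haar measures. Functions on $[L]_G$ are viewed as functions on $\grp Q(\A)$.

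\begin{definition}
The \emph{inner period} attached to $\gamma\in G$ is
\[
\Per_\gamma(f)=\sum_{\gamma'\in H\bs G/Q:\ \gamma'\sim\gamma}\ \int_{[Q_{\gamma'}]_G}(\delta_Q^{\frac12}f)(hq_{\gamma'})\ dh,\qquad f\in\PE([L]_G).
\]
Let $\Nul_Q$ be the space of $f\in\PE([L]_G)$ such that $\Per_\gamma(R(l)f)=0$ for all $\gamma\in G$ and $l\in\grp L(\A)$. An automorphic form on $[L]_G$ is \emph{$(H,Q)$-distinguished} if it is orthogonal to $\Nul_Q$.
\end{definition}

The sum has a single term if the Hasse principle holds for $H^1(F,\grp Q_\gamma)$.

\begin{lemma}\label{lem: Mackey}
The inner periods converge absolutely, and $\Nul_Q$ is the annihilator of the functions $(\Theta_\Phi)_Q^1$, $\Phi\in C_c^\infty(\mathbb X)$. Consequently, $\Nul_Q$ is stable under $\Mul_L$ and $\Eis(\Ind_Q\Nul_Q)\subseteq\Nul$.
\end{lemma}

\begin{proof}
We unfold and collect equivalent double cosets:
\begin{align*}
(f,(\Theta_\Phi)^1_Q)&=\int_{[Q]_G}(\delta_Q^{\frac12}f)(q)\Theta_\Phi(q)\ dq
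=\sum_{\gamma'\in H\bs G/Q}\int_{A_GQ_{\gamma'}\bs\grp Q(\A)}(\delta_Q^{\frac12}f)(q)\Phi(\gamma'q)\ dq\\
&=\sum_{\gamma\in G/\sim}\int_{A_G\grp Q_\gamma(\A)\bs\grp Q(\A)}\delta_Q(q)^{\frac12}\Per_\gamma(R(q)f)\,\Phi(\gamma q)\ dq.
\end{align*}
The last integrals are with respect to the semi-invariant quotient measures.

For $\Phi\ge0$ the identity also holds for $f_N=\norm\cdot_Q^{-N}$, and the left side is finite when $N$ is large. Hence $\Per_\gamma(R(q)f_N)$ is finite for almost all $q$. Since $R(q)f_N$ is comparable to $f_N$, locally uniformly in $q$, the period $\Per_\gamma(R(q)f)$ converges absolutely for every $q$ and is continuous in $q$.

As a functional of $\Phi$, the right side is a Radon measure on $\mathbb X$. Its summands are carried by disjoint $\grp Q(\A)$-orbits, so it vanishes if and only if each density vanishes. This proves the first assertion. The rest follows from Lemma \ref{lem: stable} and the formula
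\[
(\Eis\phi,\Theta_\Phi)=\int_K(\phi^k,(\Theta_{R(k)\Phi})_Q^1)\ dk.\qedhere
\]
\end{proof}

\section{Constant terms of theta series}\label{sec: decay}
In this section we choose $P_0\subseteq Q$. For $z\in\zzz_L$ let $\check z(\xi)=z(-\xi)$, which is the transpose of $z$.

\begin{proposition}\label{prop: decay}
There exist a polynomial $z\in\BB$ and a number $N$ such that for all $\Phi\in C_c^\infty(\mathbb X)$ and all $s\ge0$,
\[
\abs{\check z(\Theta_\Phi)_Q(g)}\ll_{\Phi,s}e^{-s\sprod\omega{H_Q(g)}}\norm g_Q^N,\qquad g\in\grp G(\A).
\]
\end{proposition}

It is essential that $z$ does not depend on $\Phi$ and that $N$ does not depend on $s$.

\subsection{Reduction to cones}
\begin{lemma}\label{lem: cones}
The period $\Per$ is a finite sum of functionals of the form
\begin{equation}\label{eq: cone}
f\mapsto\int\int_{\R_{\ge0}^r}f(ue^{Z(t)}y)\,e^{-\sum c_it_i}\ dt\ d\mu(u,y),\qquad Z(t)=\sum_{i=1}^rt_iZ_i.
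\end{equation}
Here the $Z_i\in\aaa_0^G$ are dominant and linearly independent, $c_i\in\R$, and $\mu$ is a finite measure of compact support on $\grp U_0(\A)\times\grp G(\A)$.
\end{lemma}

\begin{proof}
Since $\grp H^\circ(\A)\bs\grp H(\A)$ is compact, we may assume that $\grp H$ is connected. The partition of \cite[Lemma 6.4]{A1} for $\grp H$ writes $\Per(f)$ as a finite sum, over the standard parabolic subgroups $\grp P'=\grp M'\ltimes\grp U'$ of $\grp H$, of integrals of $f(ue^Zy)e^{-\sprod{2\rho_{P'}}Z}$. The variables $u\in\grp U'(\A)$ and $y\in\grp H(\A)$ range over compact sets. The variable $Z$ ranges over the positive chamber of $\aaa_{M'}$ modulo $\aaa_{M'}\cap\aaa_G$.

Subdivide this chamber into finitely many simplicial cones, on each of which no weight of $\aaa_{M'}$ in the Lie algebra of $\grp G$ changes sign. The interior of such a cone determines a parabolic subgroup of $\grp G$ whose unipotent radical contains $\grp U'$. Some element of $G$ conjugates the cone into the dominant chamber and this radical into $\grp U_0$. As $f$ is left $A_GG$-invariant, the lemma follows.
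\end{proof}

\subsection{Bruhat cells}
Let $\grp P=\grp M\ltimes\grp U_P$ be standard. For a function $\phi$ on $\YY_Q$ we have
\[
(\Eis\phi)_P=\sum_{w}T_w\phi,\qquad T_w\phi(g)=\int_{U_P\bs\grp U_P(\A)}\sum_{\gamma\in Q\bs QwP}\phi(\gamma ug)\ du,
\]
where $w\in N_G(T)$ ranges over representatives of $Q\bs G/P$. Let $\grp Q^w=(\grp L\cap w\grp Pw^{-1})\grp U$, a parabolic subgroup with Levi part $\grp L^w=\grp L\cap w\grp Mw^{-1}$. Unfolding gives $T_w\phi=T'_w(\phi_{Q^w})$, where for a function $\phi'$ on $\YY_{Q^w}$
\[
T'_w\phi'(g)=\sum_{m\in(M\cap w^{-1}Qw)\bs M}\ \int_{(\grp U_P\cap w^{-1}\grp Qw)(\A)\bs\grp U_P(\A)}\phi'(wumg)\ du.
\]
View $Z\in\aaa_M^G$ as an element of $\zzz_M$, and $wZ$ as an element of $\zzz_{L^w}$. A change of variables in $u$ gives
\begin{equation}\label{eq: intertwine}
Z\,T'_w\phi'=T'_w\bigl((wZ)\phi'\bigr).
\end{equation}
These formulas hold whenever the expressions converge absolutely together with their derivatives.

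\subsection{Proof of Proposition \ref{prop: decay}}
For each functional \eqref{eq: cone} put $d_i=\sprod{\rho_{P_0}}{Z_i}-c_i$. Let $z$ be the product, over these finitely many functionals, of
\[
\prod_{i=1}^r\ \prod_{Z\in\WW^GZ_i:\ \sprod\omega Z>0}(Z+d_i).
\]
This is a transverse element of $\zzz_L$. Choose $N'>\max\abs{c_i}$. By \eqref{eq: Eisbound} and \eqref{eq: Siegel} there is $N_1$ such that for each of the functionals,
\begin{equation}\label{eq: N1}
\sum_{\gamma\in Q\bs G}\norm{\gamma ue^{Z(t)}y}_Q^{-N_1}\ll e^{-N'\sum t_i}
\end{equation}
for $u\in\grp U_0(\A)$ and $y$ in a compact set.

Fix $s\ge0$ and a compact open subgroup $J$ of the group of finite adelic points of $\grp G$. We write $p(\phi)$ for any finite sum of seminorms
\[
\sup_g\abs{R(X)\phi(g)}e^{-s\sprod\omega{H_Q(g)}}\norm g_Q^{N_1},
\]
with $X$ in the enveloping algebra. We claim that
\begin{equation}\label{eq: claim}
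\abs{\Per(\Eis(z\phi))}\ll p(\phi),\qquad\phi\in C_c^\infty(\YY_Q)^J.
\end{equation}
Granting this, \eqref{eq: theta} and \eqref{eq: conv} give, for every $\phi\in C_c^\infty(\YY_Q)$,
\[
\abs{(\phi,\check z(\Theta_\Phi)_Q)}=\abs{\Per(\Eis(zR(h)\phi))}\ll\int_{\YY_Q}\abs{\phi(g)}e^{-s\sprod\omega{H_Q(g)}}\norm g_Q^{N_0+N_1}\ dg.
\]
This is the proposition, with $N=N_0+N_1$. It suffices to prove \eqref{eq: claim} with $\Per$ replaced by one functional \eqref{eq: cone}.

\emph{Step 1: expansion in constant terms.} Let $\grp P_j$ be the standard parabolic subgroup defined by $Z_j$ and let $\grp U_j$ be its unipotent radical. Let $e_j$ be the operator of averaging over $U_j\bs\grp U_j(\A)$. The $e_j$ are commuting idempotents on functions on $U_0\bs\grp G(\A)$. For every $n$, a smooth right $J$-invariant function $\Psi$ on this space satisfies
\begin{equation}\label{eq: Poincare}
\sup_u\abs{(1-e_j)\Psi(ue^{Z(t)}y)}\ll_n e^{-nt_j}\sum_X\sup_u\abs{R(X)\Psi(ue^{Z(t)}y)}.
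\end{equation}
Here $u\in\grp U_0(\A)$, $y$ lies in a compact set, and $X$ ranges over a finite set depending on $n$ (cf.~\cite[I.2.10]{MW}). Indeed, we may restrict $u$ to a compact set. The function $v\mapsto\Psi(vue^{Z(t)}y)$ then lives on a fixed compact quotient of $\grp U_j(\R)$. Its deviation from its mean is bounded by a multiple of the sup norm of its image under any positive power of an invariant Laplacian. Finally, $\Ad(ue^{Z(t)}y)^{-1}$ is $O(e^{-ct_j})$ on the Lie algebra of $\grp U_j$, for some $c>0$.

For $I\subseteq\{1,\dots,r\}$ let $P_I=\bigcap_{i\in I}P_i$ and $D_I=\prod_{j\notin I}(1-e_j)$. Expanding $\prod_j(e_j+(1-e_j))$ gives $f=\sum_ID_If_{P_I}$. Fix $I$, put $P=P_I$, and fix $w\in Q\bs G/P$. We have to bound
\begin{equation}\label{eq: term}
\int_{\R^r_{\ge0}}(D_IT_w(z\phi))(ue^{Z(t)}y)\,e^{-\sum c_it_i}\ dt.
\end{equation}

\emph{Step 2: factoring out derivatives.} Let $I_w=\{i\in I:\sprod\omega{wZ_i}>0\}$. We have $z=z'\prod_{i\in I_w}(wZ_i+d_i)$ with $z'\in\zzz_{L^w}$. Put $\Psi=T'_w(z'\phi_{Q^w})$. By \eqref{eq: intertwine},
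\[
T_w(z\phi)=\prod_{i\in I_w}(Z_i+d_i)\,\Psi.
\]
On $\YY_P$, left translation by $A_M$ commutes with left translation by $\grp U_0(\A)$, and hence with $D_I$. By the choice of $d_i$, the integrand of \eqref{eq: term} is therefore
\begin{equation}\label{eq: derivative}
\Bigl(\prod_{i\in I_w}\frac\partial{\partial t_i}\Bigr)\Bigl[(D_I\Psi)(ue^{Z(t)}y)\,e^{-\sum c_it_i}\Bigr].
\end{equation}

\emph{Step 3: estimating $\Psi$.} At a point with Iwasawa component $k\in K$, the operator $z'$ is right differentiation by $\Ad(k)^{-1}$ of a fixed element. Hence for each $X$ there is a finite set of $X'$ such that
\[
\abs{R(X)\Psi}\ll\sum_{X'}T_w\bigl(\abs{R(X')\phi}\bigr).
\]
Write $Z(t)=Z'+Z''$ with $Z'=\sum_{i\in I}t_iZ_i\in\aaa_M$. In the value of the right side at $ue^{Z(t)}y$, the derivatives of $\phi$ are evaluated at points of
\[
wM\grp U_0(\A)e^{Z(t)}y=e^{wZ'}wM\grp U_0(\A)e^{Z''}y.
\]
By \eqref{eq: height}, $\sprod\omega{H_Q(\cdot)}\le\sprod\omega{wZ'}+C(1+\sum_{j\notin I}t_j)$ on this set. With \eqref{eq: N1} we get
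\[
\abs{R(X)\Psi(ue^{Z(t)}y)}\ll p(\phi)\exp\Bigl(s\sprod\omega{wZ'}+Cs\sum_{j\notin I}t_j-N'\sum_it_i\Bigr).
\]
If $I$ is not the whole index set, apply \eqref{eq: Poincare}, with $n$ large in terms of $s$, to the factor of $D_I$ for which $t_j$ is largest. Bound the other factors trivially. In all cases
\begin{equation}\label{eq: final}
\abs{(D_I\Psi)(ue^{Z(t)}y)}\ll p(\phi)\exp\Bigl(s\sprod\omega{wZ'}-N'\sum_it_i\Bigr).
\end{equation}

The case $s=0$ of \eqref{eq: final} shows that the bracket in \eqref{eq: derivative} decays exponentially in $t$. The same argument applies to its $t_i$-derivatives for $i\in I_w$. Thus \eqref{eq: term} is, up to sign, the integral of this bracket over the face where $t_i=0$ for all $i\in I_w$. On that face $\sprod\omega{wZ'}\le0$. So \eqref{eq: final} bounds \eqref{eq: term} by a multiple of $p(\phi)$, which proves \eqref{eq: claim}.\qed

\section{The opposite parabolic subgroup}\label{sec: opposite}
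\subsection{Contraction}
Write $g\in\grp U(\A)\ell(g)K$ with $\ell(g)\in\grp L(\A)$. Fix a cocharacter $\nu$ of the split center of $\grp L$ with positive weights on $\bar{\grp U}$. The map $(\tau,\bar u)\mapsto\bar u_\tau=\nu(\tau)\bar u\nu(\tau)^{-1}$ is polynomial in $\tau$. It therefore makes sense for all $\tau\in\A$, and $\bar u_0=1$.

\begin{lemma}\label{lem: contraction}
There are $C_1,C_2>0$ with the following property. Let $\bar u\in\bar{\grp U}(\A)$, let $\tau\in\A$ satisfy $\abs{\tau_v}\le1$ for all $v$, and put $m=\ell(\bar u_\tau)^{-1}\ell(\bar u)$. Then
\[
0\le\log\norm m\le C_1-C_2\sprod\omega{H_Q(m)}.
\]
\end{lemma}

\begin{proof}
Let $V$ be an $F$-rational representation of the adjoint group. At each place use the maximum norm for a basis of $\nu$-weight vectors. Let $x\in V^{\grp U}(F_v)$ be a weight vector. Then $\bar u^{-1}x=\sum_{j\ge0}x_j$, where the weight of $x_j$ exceeds that of $x$ by $j$, and $\bar u_\tau^{-1}x=\sum\tau^jx_j$. Hence $\norm{\bar u_\tau^{-1}x}_v\le\norm{\bar u^{-1}x}_v$.

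Now $g^{-1}x\in K_v\ell(g)^{-1}x$, and $\grp L$ preserves the weight spaces of $V^{\grp U}$. So the operator norm of $m_v$ on $V^{\grp U}(F_v)$ is at most a constant $c_v$ depending only on $V$, with $c_v=1$ for almost all $v$.

First take $V$ whose highest weight is a multiple of a fundamental weight $\varpi$ of $Q$. We find that $\sprod\varpi{H_Q(m)}$ is bounded above. Since $\omega$ is a positive combination of all these weights, $\norm{H_Q(m)}\le C-C'\sprod\omega{H_Q(m)}$ with $C,C'>0$.

Next take $V$ containing a vector whose stabilizer is exactly $\grp U$, which exists by Chevalley's theorem. The image of $\grp L$ in the adjoint group acts faithfully on $V^{\grp U}$. By Cramer's rule the height of $m$ in $\GL(V^{\grp U})$ is $\ll\abs{\det(m|V^{\grp U})}^{-1}$. Thus $\log\norm m\ll1+\norm{H_Q(m)}$, and the lemma follows.
\end{proof}

\subsection{An adelic Langlands lemma}
For $\phi\in\PE_Q$ let
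\[
\Rad\phi(g)=\int_{\bar{\grp U}(\A)}\phi(\bar ug)\ d\bar u,
\]
a function on $\YY_{\bar Q}$. Let $z$ and $N$ be as in Proposition \ref{prop: decay}.

\begin{proposition}\label{prop: Langlands}
Let $\phi\in\PE_Q$ satisfy $\Eis(\Mul_L\phi)\subseteq\Nul$. Then for all $k\in K$ and all $\Phi$,
\[
\bigl((\Rad\phi)^k,\check z(\Theta_\Phi)^1_Q\bigr)=0,
\]
the integral being absolutely convergent.
\end{proposition}

\begin{proof}
Replacing $\phi$ by $R(k)\phi$, we may take $k=1$. Let $\Xi=\check z(\Theta_\Phi)_Q$ and
\[
B(x,y)=\int_{[L]_G}\phi(lx)\Xi(ly)\delta_Q(l)^{-1}\ dl.
\]
This function is continuous and left $\grp U(\A)$-invariant in each variable, and $B(lx,ly)=\delta_Q(l)B(x,y)$. With $m$ as in Lemma \ref{lem: contraction}, the rapid decay of $\phi$ and Proposition \ref{prop: decay} give
\[
\abs{B(\bar u,\bar u_\tau)}\ll_s\delta_Q(\ell(\bar u))\,e^{s\sprod\omega{H_Q(m)}}\norm m^N.
\]
Taking $s=1+NC_2$ we obtain
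\begin{equation}\label{eq: dominate}
\abs{B(\bar u,\bar u_\tau)}\ll\delta_Q(\ell(\bar u))\,e^{\sprod\omega{H_Q(m)}}\ll\delta_Q(\ell(\bar u)).
\end{equation}

Let $S$ be a large finite set of places containing $\infty$ and at least one prime. We assume that $\phi$ and $\Xi$ are right $K^S$-invariant and that $\nu(\mathbb Z_p^\times)\subseteq K_p$ for $p\notin S$. Let $b$ be the product of the primes in $S$. Define $\tau_n\in\Q_S^\times$ to be $b^n$ at the finite places and $b^{-n}$ at $\infty$, so that $\tau_n\to0$ in $\Q_S$. Put $t=\nu(\tau_n)$. Then $t$ is the product of the rational point $\nu(b^n)$, an element $a\in A_L$, and a central element of $\grp L(\A)$ lying in $K^S$. Therefore $\phi(t^{-1}g)=\phi(a^{-1}g)$, and this function belongs to $\Mul_L\phi$. By hypothesis,
\[
\int_KB(t^{-1}kt,k)\ dk=\bigl(R(t)\Eis(z\phi(a^{-1}\cdot)),\Theta_\Phi\bigr)=0.
\]

The function $g\mapsto B(t^{-1}gt,g)$ is right $K^S$-invariant and transforms by $\delta_Q$ on the left under $\grp Q(\A)$. Its integral over $K$ is thus a positive multiple of its integral over $\bar{\grp U}(\Q_S)$. After a change of variables,
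\[
\int_{\bar{\grp U}(\Q_S)}B(\bar u,\bar u_{\tau_n})\ d\bar u=0.
\]
The function $\delta_Q(\ell(\bar u))$ is integrable over $\bar{\grp U}(\Q_S)$. By \eqref{eq: dominate} and dominated convergence, $\int_{\bar{\grp U}(\Q_S)}B(\bar u,1)\,d\bar u=0$.

The same then holds for the integral over $\bar{\grp U}(\Q_S)(\bar{\grp U}(\A)\cap K^S)$, and these sets exhaust $\bar{\grp U}(\A)$ as $S$ grows. For $\tau=0$, \eqref{eq: dominate} gives $\abs{B(\bar u,1)}\ll e^{\sprod{2\rho_Q+\omega}{H_Q(\bar u)}}$, which is integrable over $\bar{\grp U}(\A)$ \cite[II.1.6]{MW}. Hence
\[
\int_{\bar{\grp U}(\A)}B(\bar u,1)\ d\bar u=0.
\]
Our bounds also hold with $\abs\phi$ and $\abs\Xi$ in place of $\phi$ and $\Xi$. By Fubini's theorem the last integral equals $((\Rad\phi)^1,\Xi^1)$.
\end{proof}

\begin{corollary}\label{cor: opposite}
Let $\phi\in\PE_{\bar Q}$ satisfy $\Eis(\Mul_L\phi)\subseteq\Nul$. Then $\beta\phi\in\Ind_{\bar Q}\Nul_Q$ for some $\beta\in\BB$. The same holds with $Q$ and $\bar Q$ interchanged.
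\end{corollary}

\begin{proof}
Write $\phi=\sum_i\theta^{\bar Q}_{\varphi_i}$ with $\varphi_i\in\Sec_{P_i}$, and put $P_i'=(P_i\cap L)U$. By Lemma \ref{lem: poles} there is $\beta_0\in\BB$ such that $\varphi_i'=M_{P'_i|P_i}(\beta_0\varphi_i)\in\Sec_{P_i'}$ for all $i$. Moreover $\phi'=\sum_i\theta^Q_{\varphi'_i}$ satisfies
\[
\Eis(\beta'\phi')=\Eis(\beta'\beta_0\phi)\in\Nul,\qquad\beta'\in\Mul_L.
\]
Write $\theta^Q_{\varphi_i'}$ with a contour far in the positive chamber of $P_i'$. On such a contour, integration over $\bar{\grp U}(\A)$ is the operator $M_{P_i|P'_i}(\lambda)$, which is inverse to $M_{P_i'|P_i}(\lambda)$. Hence $\Rad\phi'=\beta_0\phi$.

Proposition \ref{prop: Langlands} now gives $((z\beta_0\phi)^k,(\Theta_\Phi)_Q^1)=0$ for all $k$ and $\Phi$. By Lemma \ref{lem: Mackey} we may take $\beta=z\beta_0$.
\end{proof}

\subsection{Traces of multipliers}
Define $\Tr:\Mul_L\to\Mul_G$ by
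\[
\Tr\beta(\xi)=\sum_{w\in\WW^L\bs\WW^G}\beta(w\xi).
\]

\begin{lemma}\label{lem: trace}
For every $f\in\PE$ there exist $\beta\in\BB$ and $\phi\in\PE_Q$ such that
\[
\Eis(\beta'\phi)=\Tr(\beta'\beta)f\qquad\text{for all }\beta'\in\Mul_L.
\]
\end{lemma}

\begin{proof}
If $(\beta,\phi)$ has this property then so does $(\beta''\beta,\beta''\phi)$ for any $\beta''\in\BB$. The assertion is therefore additive in $f$. We may assume that $f=\theta_\varphi$, where the values of $\varphi\in\Sec_P$ have infinitesimal character $\chi$. Then $\Tr(\beta'\beta)f$ is the sum over $w\in\WW^L\bs\WW^G$ of the pseudo Eisenstein series attached to the sections
\begin{equation}\label{eq: coset}
\lambda\mapsto(\beta'\beta)(w(\chi+\lambda))\,\varphi(\lambda).
\end{equation}
For the same reason we may treat each coset separately. Let $Y$ be the component of $w^{-1}\omega^\vee$ orthogonal to $\aaa_M$.

Suppose that $Y\ne0$. The function $\xi\mapsto\sprod\xi{wY}-\sprod\chi Y$ vanishes on $w(\chi+\aaa_{M,\C}^*)$, and $\sprod\omega{wY}=\norm Y^2\ne0$. Let $\beta$ be the product of its $\WW^L$-conjugates. Then \eqref{eq: coset} is zero and we take $\phi=0$.

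Suppose that $Y=0$, so that $w^{-1}\omega^\vee\in\aaa_M$. Two elements of $\aaa_0$ which are conjugate under $\WW^G$ are conjugate under $W$, as one sees by moving both into compatible dominant chambers. We may therefore choose $w$ in its coset so that it lifts the class in $W$ of some $n\in N_G(T)$. Then $nMn^{-1}\subseteq L$. Transport by $n$ turns $\varphi$ into $\varphi_1\in\Sec_{P_1}$, where $P_1=nPn^{-1}$. The pseudo Eisenstein series attached to \eqref{eq: coset} is $\theta_{\beta'\beta\varphi_1}$. Put $P'=(P_1\cap L)U$, choose $\beta$ by Lemma \ref{lem: poles}, and take $\phi=\theta^Q_{\varphi'}$ with $\varphi'=M_{P'|P_1}(\beta\varphi_1)$.
\end{proof}

\section{The main result}\label{sec: main}
\subsection{Distinguished Eisenstein series}
For any automorphic form $\psi$ on $\YY_Q$, the Eisenstein series $E(\psi,\lambda)=\Eis\psi_\lambda$ continues meromorphically to $(\aaa_L^G)^*_\C$. It takes values in the functions of uniform moderate growth, and its singularities lie along root hyperplanes \cite[\S2.3]{BL}.

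Call $\xi\in\hhh_\C^*$ \emph{generic} if $\beta(-\xi)\ne0$ for all $\beta\in\BB$ and $\sprod\xi{w\omega^\vee}\ne\sprod\xi{\omega^\vee}$ for all $w\in\WW^G\setminus\WW^L$. For such $w$ we have $\sprod\omega{\omega^\vee-w\omega^\vee}>0$. So the non-generic points form a countable union of hyperplanes, none of them parallel to $\omega$.

\begin{theorem}\label{thm: GL}
Let $\psi$ be an automorphic form on $\YY_Q$ whose generalized infinitesimal character $\xi$ is generic. Assume that $E(\psi,\lambda)$ is holomorphic at $\lambda=0$. Then $E(\psi,0)$ is $H$-distinguished if and only if $\psi^k$ is $(H,Q)$-distinguished for all $k\in K$.
\end{theorem}

\begin{proof}
Put $E=E(\psi,0)$. We first isolate $\psi$ in the constant term $E_Q$. In the range of convergence, $E(\psi,\lambda)_Q$ is $\psi_\lambda$ plus the sum of the $T_w\psi_\lambda$ over the non-trivial cosets in $Q\bs G/Q$. The generalized infinitesimal characters of $(\psi_\lambda)_{Q^w}$ lie in $\WW^L\xi+\lambda$. By \eqref{eq: intertwine} there is $n$, independent of $\lambda$, such that $E(\psi,\lambda)_Q-\psi_\lambda$ is killed by
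\[
\prod_{w\in\WW^G\setminus\WW^L}\bigl(\omega^\vee-\sprod{\xi+\lambda}{w\omega^\vee}\bigr)^n\in\zzz_L.
\]
By meromorphic continuation this remains true at $\lambda=0$. Since $\xi$ is generic, there is a polynomial $\kappa$ in $\omega^\vee$ such that $\kappa\equiv1$ at $-\xi$ and $\kappa$ vanishes to high order at $-w\xi$ for every $w\notin\WW^L$. Then
\begin{equation}\label{eq: isolate}
(\Eis(\kappa\phi),E)=(\kappa\phi,E_Q)=(\phi,\psi),\qquad\phi\in\PE_Q.
\end{equation}

Suppose that $E$ is $H$-distinguished. By Lemma \ref{lem: Mackey} and \eqref{eq: isolate}, $(\phi,\psi)=0$ for all $\phi\in\Ind_Q\Nul_Q$. This space is stable under multiplication by $K$-finite functions on $\grp Q(\A)\bs\grp G(\A)$, so $(\phi^k,\psi^k)=0$ for every $k$. The map $\phi\mapsto\phi^k$ is onto $\Nul_Q$ by Frobenius reciprocity. Hence $\psi^k$ is $(H,Q)$-distinguished.

Conversely, suppose that every $\psi^k$ is orthogonal to $\Nul_Q$. We claim that it is also orthogonal to $\Nul_{\bar Q}$. Any $f'\in\Nul_{\bar Q}$ equals $\phi^1$ for some $\phi\in\Ind_{\bar Q}\Nul_{\bar Q}$. By Lemma \ref{lem: Mackey}, Corollary \ref{cor: opposite} applies to $\phi$. Thus $\beta f'\in\Nul_Q$ for some $\beta\in\BB$. Choose $\beta'$ with $\beta'\beta\equiv1$ at $-\xi$. Then $(f',\psi^k)=(\beta'\beta f',\psi^k)=0$ by \eqref{eq: jet}, as claimed.

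Now let $f\in\Nul$. Lemma \ref{lem: trace} provides $\beta_1\in\BB$ and $\phi\in\PE_Q$ with
\[
\Eis(\Mul_L\phi)\subseteq\Mul_Gf\subseteq\Nul.
\]
By Corollary \ref{cor: opposite}, $\beta_2\phi\in\Ind_Q\Nul_{\bar Q}$ for some $\beta_2\in\BB$. Choose $\beta'$ with $\beta'\beta_2\beta_1\equiv1$ at $-\xi$. Then also $\Tr(\kappa\beta'\beta_2\beta_1)\equiv1$ at $-\xi$. Using \eqref{eq: jet} for $G$, then \eqref{eq: isolate} and the claim, we get
\[
(f,E)=(\Tr(\kappa\beta'\beta_2\beta_1)f,E)=(\Eis(\kappa\beta'\beta_2\phi),E)=(\beta'\beta_2\phi,\psi)=0.\qedhere
\]
\end{proof}

For a cuspidal datum $\XX$ let $L^2_\XX([G])$ be the closure of the span of the corresponding pseudo Eisenstein series.

\begin{corollary}\label{cor: residues}
\begin{enumerate}
\item Let $\psi$ be an automorphic form on $\YY_Q$ such that $(\psi_{s\omega})^k$ is $(H,Q)$-distinguished for all $s\in\C$ and $k\in K$. Then every Laurent coefficient of $s\mapsto E(\psi,s\omega)$ is $H$-distinguished. Those which are square-integrable lie in $L^2_{H\dist}([G])$.
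\item Let $\sigma$ be a cuspidal representation of $L$ and let $\XX=[(L,\sigma)]$. Suppose that $\psi_\lambda$ is $(H,Q)$-distinguished for all $\sigma$-isotypic cusp forms $\psi$ on $[L]$ and all $\lambda$. Then $L^2_\XX([G])\subseteq L^2_{H\dist}([G])$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $f\in\Nul$. In the first part we may assume that $\psi$ has a generalized infinitesimal character, because $\Nul_Q$ is $\zzz_L$-stable. The meromorphic function $(f,E(\psi,s\omega))$ then vanishes outside a countable set, and hence identically. In the second part, $f$ is orthogonal for the same reason to all Eisenstein series induced from $\sigma$. The pseudo Eisenstein series attached to $(Q,\sigma)$ are integrals of these. By the functional equations the same argument applies to the associate parabolic subgroups.
\end{proof}

\begin{corollary}\label{cor: free}
Suppose that $\grp Q_\gamma=1$ for some $\gamma\in G$. Then $L^2_\XX([G])\subseteq L^2_{H\dist}([G])$ for every $\XX=[(M,\sigma)]$ with $M\subseteq L$.
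\end{corollary}

\begin{proof}
For $P\subseteq Q$ the inner period attached to $\gamma$ is evaluation at a point. So $\Nul_P=0$, and Corollary \ref{cor: residues} applies to $P$.
\end{proof}

For example, a maximal torus of $\PGL_n$ acts generically freely on each Grassmannian of positive dimension. Its distinguished spectrum therefore contains the whole orthogonal complement of the cusp forms.

\subsection{The distinguished spectrum}
Choose one Levi subgroup $L$ in each associate class, and a parabolic subgroup $Q$ with Levi part $L$. We now allow $Q=G$, with $\Nul_G=\Nul$. By Langlands's theorem \cite[VI.2.1]{MW}, the maps
\[
\IE_L:L^2\bigl(\iii(\aaa_L^G)^*;\Ind L^2_{\disc}([L])\bigr)^{N_G(L)}\to L^2([G]),\qquad\psi\mapsto\int E(\psi(\lambda),\lambda)\ d\lambda,
\]
are isometries for suitable measures, and $L^2([G])$ is the orthogonal sum of their images. Here $\Ind$ is unitary induction from $Q$. The superscript means that $\psi(w\lambda)=M(w,\lambda)\psi(\lambda)$ for $w\in N_G(L)$.

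For $\lambda\in\iii(\aaa_L^G)^*$ let $\DD_Q(\lambda)\subseteq L^2_{\disc}([L])$ be the closure of the space of square-integrable automorphic forms $\psi$ on $[L]$ such that $\psi_\lambda$ is $(H,Q)$-distinguished.

\begin{theorem}\label{thm: L2}
Let $\grp H$ be any reductive subgroup of $\grp G$. The function $\sum_L\IE_L(\psi_L)$ belongs to $L^2_{H\dist}([G])$ if and only if $\psi_L(\lambda)\in\Ind\DD_Q(\lambda)$ for every $L$ and almost every $\lambda$. In other words, \eqref{eq: main} holds.
\end{theorem}

\begin{proof}
Both conditions can be tested on $K$-isotypic components, so we fix a $K$-type. Write $\psi_L=\sum_\chi\psi_{L,\chi}$ according to the countably many infinitesimal characters $\chi$ of $L^2_{\disc}([L])$. Each $\psi_{L,\chi}$ takes values in a finite-dimensional space of automorphic forms. The corresponding Eisenstein series are holomorphic for imaginary $\lambda$, and $\chi+\lambda$ is generic for almost all such $\lambda$. By Theorem \ref{thm: GL}, or by definition if $L=G$, the second condition is equivalent to the following one:
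\begin{equation}\label{eq: fiber}
\text{for all $L,\chi$ and almost all $\lambda$,}\quad E(\psi_{L,\chi}(\lambda),\lambda)\perp\Nul.
\end{equation}
By the Plancherel formula, \eqref{eq: fiber} implies that $\sum_L\IE_L(\psi_L)\perp\Nul$.

For the converse let $\Omega$ be the measure space of triples $(L,\chi,\lambda)$ modulo $N_G(L)$. We claim that the map $\Omega\to\hhh_\C^*/\WW^G$ given by $\chi+\lambda$ is injective off a null set. Remove from $\chi+\iii(\aaa_L^G)^*$ its intersections with those subspaces $w(\chi'+(\aaa_{L'}^G)^*_\C)$ which do not contain it. This is a null set. If two remaining points satisfy $w(\chi+\lambda)=\chi'+\lambda'$, then $w\aaa_L=\aaa_{L'}$. The conjugacy statement in the proof of Lemma \ref{lem: trace}, applied to a general element of $\aaa_L$, shows that $w$ lies in $\WW^{L'}$ times a lift of an element of $W$. So $L=L'$ and the two triples are conjugate under $N_G(L)$.

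The space $L^2_{H\dist}([G])$ is closed and $\grp G(\A)$-invariant, because $\Nul$ is stable under the $K$-finite Hecke algebra. It is therefore stable under the spectral projections of $\zzz_G$. By the claim, these include multiplication by the characteristic function of any measurable subset of $\Omega$. Hence, if $\sum_L\IE_L(\psi_L)$ is distinguished and $f\in\Nul$, then $(f,E(\psi_{L,\chi}(\lambda),\lambda))=0$ almost everywhere. Letting $f$ range over a countable subset of $\Nul$ which is dense for the topology of rapid decay, we obtain \eqref{eq: fiber}.
\end{proof}

\section{The case of symmetric pairs}\label{sec: sym}
\subsection{}
Let $\iota$ be an involution of $\grp G$ over $F$ and let $\grp H$ be an open subgroup of $\grp G^\iota$. Put $\iota_\gamma=\Int(\gamma)^{-1}\circ\iota\circ\Int(\gamma)$ and
\[
\Gamma_L=\{\gamma\in G:\iota_\gamma(\grp L)=\grp L\text{ and }\iota_\gamma=-1\text{ on }\aaa_L^G\}.
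\]
For $\gamma\in\Gamma_L$ we have $\iota_\gamma(\grp Q)=\bar{\grp Q}$. So $\grp Q_\gamma$ is the symmetric subgroup $\grp L_\gamma=\grp L\cap\gamma^{-1}\grp H\gamma$ of $\grp L$.

\begin{lemma}\label{lem: open}
Let $\gamma\in\Gamma_L$ and $\gamma'\sim\gamma$. After multiplying $\gamma'$ on the right by an element of $U$, we have $\gamma'\in\Gamma_L$. Every $q\in\grp Q(\A)$ with $\gamma'q\in\grp H(\A)\gamma$ then lies in $\grp L(\A)$ and satisfies $H_Q(q)=0$.
\end{lemma}

\begin{proof}
We have $\iota_\gamma=\Int(q)^{-1}\iota_{\gamma'}\Int(q)$. So the $F$-subgroup $\iota_{\gamma'}(\grp Q)=q\bar{\grp Q}q^{-1}$ is opposite to $\grp Q$, and we can make it equal to $\bar{\grp Q}$ by an element of $U$. Then $q\in\grp L(\A)$ and $\gamma'\in\Gamma_L$. Put $s(g)=g^{-1}\iota(g)$. The element $q^{-1}\iota_{\gamma'}(q)=s(\gamma)s(\gamma')^{-1}$ is rational, so $-2H_Q(q)=0$.
\end{proof}

Thus $\Gamma_LQ$ is a union of equivalence classes. For $\gamma\in\Gamma_L$, the period $\Per_\gamma$ only involves the locus $H_Q=0$ in $[L]_G$, which we identify with $[L]$. Let
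\[
\Nul(\Gamma_L)=\{f\in\PE([L]):\Per_\gamma(R(l)f)=0\text{ for all }\gamma\in\Gamma_L,\ l\in\grp L(\A)\},
\]
and let $L^2_{\disc,\Gamma_L}([L])$ be the space of vectors in $L^2_{\disc}([L])$ orthogonal to $\Nul(\Gamma_L)$. It is zero if $\Gamma_L$ is empty. If $\Gamma_L=H\gamma L$, it is the discrete part $L^2_{\disc,L_\gamma\dist}([L])$ of the distinguished spectrum of $(L,L_\gamma)$.

\begin{lemma}\label{lem: nonopen}
There is $z_1\in\zzz_L$, a product of affine functions which are non-constant along $(\aaa_L^G)^*$, such that $\Per_\gamma(R(l)z_1f)=0$ for all $f\in\PE([L]_G)$, $l\in\grp L(\A)$ and $\gamma\notin\Gamma_LQ$.
\end{lemma}

\begin{proof}
We show that each integral over $[Q_\gamma]_G$ with $\gamma\notin\Gamma_LQ$ vanishes. Every minimal parabolic $F$-subgroup contains a maximal split torus stable under a given $F$-involution \cite[Lemma 2.4]{HW}. Changing $\gamma$ in $\gamma Q$, we may thus assume that $\iota_\gamma(\grp T)=\grp T$.

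Write $\iota_\gamma(\grp Q)=\grp Q'=\grp L'\ltimes\grp U'$ and $\grp M=\grp L\cap\grp L'$. Both factors of the Levi decomposition $\grp Q\cap\grp Q'=\grp M\ltimes\grp V$ are $\iota_\gamma$-stable. Hence $\grp Q_\gamma=\grp M_\gamma\ltimes\grp V^{\iota_\gamma}$, where $\grp M_\gamma=\grp M\cap\gamma^{-1}\grp H\gamma$. The projection of $\grp V^{\iota_\gamma}$ to $\grp L$ is all of $\grp L\cap\grp U'$, since $X+\iota_\gamma X$ projects to $X$ for every $X$ in the Lie algebra of $\grp L\cap\grp U'$. The integral is therefore a multiple of
\[
\int_{[M_\gamma]_G}(z_1f)_{L\cap Q'}(hl)\eta(h)\ dh,
\]
where $\eta$ is a product of powers of modulus characters.

Fix a basis of $\aaa_L^G$. Since $\gamma\notin\Gamma_L$, some basis vector $Y$ has $Z=Y+\iota_\gamma Y\ne0$. The inner product of $Z$ with $Y$ is $\frac12\norm Z^2$, so the linear function $Z$ is non-constant along $(\aaa_L^G)^*$. The group $e^{\R Z}$ lies in $A_M\cap\grp M_\gamma(\A)$. Hence the last integral vanishes as soon as $z_1$ is divisible in $\zzz_M$ by $Z+d$, for a constant $d$ determined by $\eta$ and $\rho_{L\cap Q'}$. Differentiation under the integral is justified by the majorant $f_N$ in the proof of Lemma \ref{lem: Mackey}.

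The involution $\iota_\gamma$ acts on $\aaa_0^G$ as an automorphism of the root system, and the modulus characters are sums of roots with bounded multiplicities. So only finitely many pairs $(Z,d)$ occur. Let $z_1$ be the product of all $\WW^L$-conjugates of these $Z+d$.
\end{proof}

\begin{theorem}\label{thm: sym}
For every symmetric pair $(G,H)$,
\[
L^2_{H\dist}([G])=\bigoplus_{[L]:\ \Gamma_L\ne\emptyset}\IE_L\Bigl(L^2\bigl(\iii(\aaa_L^G)^*;\Ind L^2_{\disc,\Gamma_L}([L])\bigr)^{N_G(L)}\Bigr).
\]
\end{theorem}

\begin{proof}
Define $\Nul^\circ\subseteq\PE([L]_G)$ like $\Nul_Q$, but using only $\gamma\in\Gamma_L$. By Lemma \ref{lem: nonopen},
\[
z_1\Nul^\circ\subseteq\Nul_Q\subseteq\Nul^\circ.
\]
Let $\psi$ be an automorphic form on $[L]$ with infinitesimal character $\chi$. For almost all imaginary $\lambda$ we have $z_1(-\chi-\lambda)\ne0$. For these $\lambda$, the form $\psi_\lambda$ is $(H,Q)$-distinguished if and only if $\psi_\lambda\perp\Nul^\circ$.

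By Lemma \ref{lem: open}, a function in $\PE([L]_G)$ lies in $\Nul^\circ$ if and only if its restriction to each slice of $[L]_G=\aaa_L^G\times[L]$ lies in $\Nul(\Gamma_L)$. In particular $\Nul^\circ$ contains the product of any element of $\Nul(\Gamma_L)$ with a Gaussian on $\aaa_L^G$. Hence, for every complex $\lambda$,
\begin{equation}\label{eq: slices}
\psi_\lambda\perp\Nul^\circ\iff\psi\perp\Nul(\Gamma_L).
\end{equation}
So $\DD_Q(\lambda)=L^2_{\disc,\Gamma_L}([L])$ for almost all $\lambda$, and we apply Theorem \ref{thm: L2}.
\end{proof}

\subsection{Examples}\label{sec: examples}
The discrete distinguished spectrum of a product of two pairs is the completed tensor product of those of the factors. Indeed, $\Nul$ contains $\Nul_1\otimes\PE_2+\PE_1\otimes\Nul_2$, which gives one inclusion. For the other, let $\psi_1,\psi_2$ be distinguished forms and let $f\in\Nul$. Pairing $f$ with a theta series in the second variable gives an element of $\Nul_1$, which is orthogonal to $\psi_1$. So pairing $f$ with $\psi_1$ in the first variable gives an element of $\Nul_2$, which is orthogonal to $\psi_2$.

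We recover \cite[Conjecture 8.5]{LO}, with our convention on test functions.

\begin{corollary}
For $(G,H)=(\Sp_{2n},\Sp_n\times\Sp_n)$, the Levi subgroups in Theorem \ref{thm: sym} are $L=\GL_{2n_1}\times\dots\times\GL_{2n_k}\times\Sp_{2m}$ with $n_1+\dots+n_k+m=n$. For these,
\[
L^2_{\disc,\Gamma_L}([L])=\bigotimes_{i=1}^kL^2_{\disc,\Sp_{n_i}\dist}([\GL_{2n_i}])\otimes L^2_{\disc,\Sp_m\times\Sp_m\dist}([\Sp_{2m}]).
\]
\end{corollary}

\begin{proof}
The set $H\bs G$ is the set of involutions $x\in G$ of trace zero. A Levi subgroup corresponds to a decomposition $V_0\oplus\bigoplus_i(V_i\oplus V_i^*)$ of the symplectic space. The set $H\bs\Gamma_L$ consists of those $x$ which preserve $V_0$ and interchange each $V_i$ with $V_i^*$. Such an $x$ amounts to a non-degenerate alternating form $\sprod{xv}{v'}$ on each $V_i$, together with a symplectic involution of trace zero on $V_0$. These exist exactly for the listed $L$. They then form one $L$-orbit, with stabilizer $\prod_i\Sp_{n_i}\times\Sp_m\times\Sp_m$.
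\end{proof}

In the next example the discrete part is determined as well.

\begin{corollary}\label{cor: unitary}
Let $E/F$ be a quadratic extension, let $\grp G=\operatorname{Res}_{E/F}\grp{GL}_n$, and let $\grp H$ be a quasi-split unitary group in $n$ variables. Then $L^2_{H\dist}([G])$ is the Hilbert direct sum of the $L^2_\XX([G])$ over the cuspidal data $\XX=[(M,\sigma_1\otimes\dots\otimes\sigma_k)]$ in which every $\sigma_i$ is Galois invariant.
\end{corollary}

\begin{proof}
Here $H\bs\Gamma_L$ is the set of hermitian matrices in $L$ which are equivalent to the one defining $H$. By the Hasse principle for hermitian forms, each $\Per_\gamma$ with $\gamma\in\Gamma_L$ is a single period over a product of unitary groups.

Let $\sigma=\otimes\sigma_i$ be as in the statement. We can choose $\gamma\in\Gamma_M$ so that all factors of $M_\gamma$ are quasi-split. By Jacquet's theorem \cite{J}, a Galois invariant cuspidal representation has a non-zero period over the quasi-split unitary group. So $\Per_\gamma$ is non-zero on $\sigma$.

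We check that $\sigma\perp\Nul(\Gamma_M)$, by the argument of \cite{BLZZ}. Let $f\in\Nul(\Gamma_M)$, and let $\pi$ be the contragredient of $\sigma$. Let $(M',\sigma')$ be a cuspidal datum of $M$, other than $\pi$, which occurs in $f$. For an unramified Hecke operator $T$ let $T(\lambda)$ be its eigenvalue on $\Ind\sigma'_\lambda$. Let $\xi'$ denote the projection of $\xi$ to $(\aaa_{M'}^M)_\C^*$. By the classification theorem of Jacquet--Shalika \cite[Theorem 4.4]{JS}, we can choose $T$ so that
\[
\prod_{w\in\WW^M}\bigl(T-T((w\xi)')\bigr)
\]
is non-zero on $\pi$. This is a polynomial in $T$ with coefficients in $\Mul_M$. It preserves $\Nul(\Gamma_M)$ and kills the pseudo Eisenstein series attached to $(M',\sigma')$. Hence the $\pi$-component of $f$ lies in $\Nul(\Gamma_M)$. It is then zero, because $\pi$ has multiplicity one and a non-zero period.

If $M=G$ this already says that $\sigma$ is distinguished. Otherwise \eqref{eq: slices} and Corollary \ref{cor: residues} give $L^2_\XX([G])\subseteq L^2_{H\dist}([G])$.

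Conversely, let $\delta$ be an irreducible constituent of $L^2_{\disc,\Gamma_L}([L])$. At a finite place $v$ which splits in $E$ we have $\grp L(F_v)=L_v'\times L_v'$. Every $\grp L_\gamma(F_v)$ with $\gamma\in\Gamma_L$ is conjugate to $\{(g,{}^tg^{-1})\}$. The spherical Hecke algebra of $L_v'$ is commutative and pointwise fixed by transposition. So for $T$ in this algebra, $T\otimes1-1\otimes T$ maps the elements of $\PE([L])$ which are unramified at $v$ into $\Nul(\Gamma_L)$. It follows that $\delta_v$ is Galois invariant at almost all split places. At unramified inert places this is automatic.

By \cite{MW89}, the cuspidal support of each factor of $\delta$ consists of twists of one cuspidal representation by real powers of $\abs\det$. By \cite[Theorem 4.4]{JS} that representation is Galois invariant. Theorem \ref{thm: sym} now gives the opposite inclusion.
\end{proof}

\begin{thebibliography}{BLZZ}

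\bibitem[A1]{A1} J. Arthur, \emph{A trace formula for reductive groups I}, Duke Math. J. \textbf{45} (1978).

\bibitem[A2]{A2} J. Arthur, \emph{A Paley--Wiener theorem for real reductive groups}, Acta Math. \textbf{150} (1983).

\bibitem[AGR]{AGR} A. Ash, D. Ginzburg and S. Rallis, \emph{Vanishing periods of cusp forms over modular symbols}, Math. Ann. \textbf{296} (1993).

\bibitem[BL]{BL} J. Bernstein and E. Lapid, \emph{On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem[BLZZ]{BLZZ} R. Beuzart-Plessis, Y. Liu, W. Zhang and X. Zhu, \emph{Isolation of the cuspidal spectrum, with applications to the Gan--Gross--Prasad conjecture}, Ann. of Math. \textbf{194} (2021).

\bibitem[Bo]{Bo} P. Boisseau, \emph{The fine spectral expansion of the Rankin--Selberg period}, arXiv:2601.02542.

\bibitem[CC]{CC} P.-H. Chaudouard and C. Chen, \emph{Generic distinction of induced representations: the case of symmetric spaces}, arXiv:2610.27458.

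\bibitem[HW]{HW} A. G. Helminck and S. P. Wang, \emph{On rationality properties of involutions of reductive groups}, Adv. Math. \textbf{99} (1993).

\bibitem[J]{J} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. \textbf{178} (2010).

\bibitem[JLR]{JLR} H. Jacquet, E. Lapid and J. Rogawski, \emph{Periods of automorphic forms}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. \textbf{103} (1981).

\bibitem[La]{La} R. P. Langlands, \emph{On the classification of irreducible representations of real algebraic groups}, in Math. Surveys Monogr. \textbf{31}, Amer. Math. Soc., 1989.

\bibitem[LO]{LO} E. Lapid and O. Offen, \emph{On the distinguished spectrum of $\Sp_{2n}$ with respect to $\Sp_n\times\Sp_n$}, Kyoto J. Math. \textbf{58} (2018); arXiv:1504.01866.

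\bibitem[LR]{LR} E. Lapid and J. Rogawski, \emph{Periods of Eisenstein series: the Galois case}, Duke Math. J. \textbf{120} (2003).

\bibitem[MW1]{MW89} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{22} (1989).

\bibitem[MW2]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. \textbf{113}, 1995.

\bibitem[M\"u]{Mu} W. M\"uller, \emph{On the singularities of residual intertwining operators}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[Sa]{Sa} Y. Sakellaridis, \emph{The Schwartz space of a smooth semi-algebraic stack}, Selecta Math. \textbf{22} (2016).

\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\bibitem[WX]{WX} K. Wang and Y. Xin, \emph{On the $\Sp_{2n}$-distinguished automorphic spectrum of $\mathrm U_{2n}$}, arXiv:2412.05518.

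\bibitem[Ya]{Ya} S. Yamana, \emph{Symplectic periods of the continuous spectrum of $\GL(2n)$}, Ann. Inst. Fourier \textbf{64} (2014).

\bibitem[Zy]{Zy} M. Zydor, \emph{Periods of automorphic forms over reductive subgroups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

\end{thebibliography}

\end{document}
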